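\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Pp}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\HS}{\mathrm{HS}}

\title[The critical window of geometric graphs]
{A dimension-uniform critical window and scaling limit
for the giant component of random geometric graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

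\begin{document}
\begin{abstract}
Place $n$ independent uniform points on $\mathbb S^{d-1}$ and link nearby
points, at a radius that gives edge density $p$. We determine how the giant
component of this graph is born in every dimension $d\ge d_0$, where $d_0$
is an absolute constant. The dimension may be fixed or may grow at any
rate. The critical window has relative width $n^{-1/3}$, the largest
components in it have order $n^{2/3}$, and their rescaled sizes converge to
Aldous's multiplicative coalescent. The window agrees with the
Erd\H{o}s--R\'enyi window $np=1+O(n^{-1/3})$ above the dimension
$(4.30\ldots)\log n$, and lies beyond it below that dimension.
The limit theorem holds on every compact homogeneous space that satisfies
one inequality for cycle densities. This includes flat tori of large fixed
dimension with any norm. No scaling limit for the critical components of a
random geometric graph of fixed dimension appears to have been known.
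The proof does not use the lace expansion.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

The Erd\H{o}s--R\'enyi graph $G(n,p)$ becomes connected at average degree
$\log n$. Long before that, at average degree one, it acquires a giant
component~\cite{ER}. Bollob\'as~\cite{Bollobas} and
{\L}uczak~\cite{Luczak} showed that the giant is born in the window
$np=1+tn^{-1/3}$, where the largest components have order $n^{2/3}$.
Aldous~\cite{Aldous} expressed their joint limit law through Brownian
excursions. He also showed that, as $t$ increases, they merge at rates
given by the products of their sizes.

In a random geometric graph of fixed dimension, the giant appears at the
critical intensity of Gilbert's continuum percolation
model~\cite{Gilbert}. Both sides of this transition are described in
Penrose's monograph~\cite{Penrose2003}. The critical graph is much less
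well understood. Dhara~\cite{Dhara} records its analysis as an open
problem; see also the closing comments of~\cite{Hofstad}. One obstacle is
that a positive fraction of the vertices lie in triangles, so that
components do not look locally like branching processes.

In very high dimension the geometry disappears. Liu, Mohanty, Schramm, and
Yang~\cite{LMSY} proved that, at constant average degree, the spherical
graph is close to $G(n,p)$ in total variation once $d\gg(\log n)^{36}$.
For connectivity no such comparison is needed: Hu~\cite{Hu} recently proved
that the Erd\H{o}s--R\'enyi law holds uniformly over all $d\ge3$. This
raises the same question for the birth of the giant, a transition that is
not decided by a local obstruction such as an isolated vertex.

We answer it in all dimensions above an absolute constant. The geometry
moves the critical point and changes the units of mass and time, and it has
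no other effect on the limit. We also find the dimension at which the
displacement of the critical point becomes smaller than the window.

\subsection{Model and main results}

Take independent uniform points $X_1,X_2,\ldots$ on $\mathbb S^{d-1}$, and
let $r$ be the angular radius of a cap of normalized measure $p$. In the
graph $G_d(n,p)$, two of the first $n$ points are adjacent when their angle
is at most $r$. Write $\mathbf L=(L_1,L_2,\ldots)\in\ell^2$ for its
component sizes, listed in decreasing order and followed by zeros.

Let $W$ be a standard Brownian motion. Let $\mathbf Z(t)$ be the decreasing
sequence of lengths of the excursions of $s\mapsto W_s+ts-s^2/2$ above its
running minimum. These are the marginals of a Markov process
$(\mathbf Z(t))_{t\in\mathbb R}$ in $\ell^2$, the \emph{standard
multiplicative coalescent}~\cite{Aldous}. We write $\Rightarrow$ for
convergence in distribution in $\ell^2$.

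\begin{theorem}[The critical window]\label{thm:main}
There are absolute constants $d_0,p_0,c,C>0$ and, for $d\ge d_0$ and
$p\le p_0$, numbers $\lambda_c,a,b\in[1/2,2]$ depending only on $(d,p)$,
with
\[
 |\lambda_c-1|+|a-1|+|b-1|\le C(e^{-cd}+p^c),
\]
such that the following holds. Let $d=d(n)\ge d_0$ be arbitrary, let
$np\asymp1$, and put
\[
 t_n=(np-\lambda_c)\,n^{1/3}/b.
\]
\begin{enumerate}
\item If $t_n\to t\in\mathbb R$, then
$a\,n^{-2/3}\,\mathbf L\Rightarrow\mathbf Z(t)$.
\item The convergence in {\rm(1)} holds jointly for finitely many initial
segments of one sample, with the same $d$ and $p$. The limit is the standard
multiplicative coalescent at the corresponding times.
\item In probability, $n^{-2/3}L_1\to0$ if $t_n\to-\infty$, and
$n^{-2/3}L_1\to\infty$ if $t_n\to+\infty$.
\end{enumerate}
\end{theorem}

If $d\to\infty$, however slowly, one may therefore take $a=b=1$. Replacing
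$\lambda_c$ by $1$ requires more. Let $\omega_*=0.609\ldots$ be the unique
root in $(0,1)$ of $(1+2\omega)^3=(1+\omega)^7(1-\omega)$, and set
\[
 c_*=\frac{-2}{\log(1-\omega_*^2)}=4.30\ldots.
\]

\begin{theorem}[Location of the window]\label{thm:dimension}
Let $np=1+tn^{-1/3}$ with $t$ fixed, and let $d=d(n)\ge3$.
If $\liminf d/\log n>c_*$, then $n^{-2/3}\mathbf L\Rightarrow\mathbf Z(t)$.
If $\limsup d/\log n<c_*$, then $n^{-2/3}L_1\to0$ in probability.
\end{theorem}

Both theorems rest on a criterion that makes no reference to the sphere.
A \emph{homogeneous model} consists of a compact metric space $X$, a
compact group $\Gamma$ acting continuously and transitively on $X$ whose
invariant probability measure $\mu$ has no atoms, and a symmetric
$\Gamma$-invariant Borel relation $\sim$. We sample $X_1,X_2,\ldots$
independently from $\mu$ and join related points. Let
$p=\Pp\{X_1\sim X_2\}>0$. The \emph{cycle excess} $\beta$ of the model is
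the least number $\beta\ge p$ such that
\begin{equation}\label{eq:cycle}
 \Pp\{X_1\sim X_2\sim\cdots\sim X_m\sim X_1\}
 \le p^m+\beta\,m^{-7}p^{m-1}\qquad\text{for all }m\ge3.
\end{equation}
In $G(n,p)$ the corresponding probability is $p^m$.

\begin{theorem}[Homogeneous spaces]\label{thm:general}
There are absolute constants $\beta_*,C>0$ with the following property.
To every homogeneous model with $\beta\le\beta_*$ one can assign numbers
\[
 \lambda_c,a,b\in[1-C\beta,1+C\beta]\subseteq[1/2,2]
\]
so that conclusions {\rm(1)--(3)} of Theorem~\ref{thm:main} hold along every
sequence of such models with $n\to\infty$ and $np\asymp1$.
\end{theorem}

The excess $\beta$ need not tend to zero. This is what allows fixed
dimensions.

\begin{corollary}[Flat tori]\label{cor:torus}
There is an absolute constant $d_1$ such that, for every fixed $d\ge d_1$
and every norm on $\mathbb R^d$, conclusions {\rm(1)--(3)} hold for the
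random geometric graph on $\mathbb R^d/\mathbb Z^d$ defined by that norm.
\end{corollary}

We have not computed $d_0$ or $d_1$; the expected condition is that the
underlying manifold has dimension greater than six. The parameters
$\lambda_c,a,b$ may depend on the radius, and the window is crossed by
adding points. We do not identify their limits as $p\to0$ with $d$ fixed.

\subsection{Related work}\label{sec:related-work}

For Gilbert's model in $\mathbb R^d$, Penrose~\cite{Penrose1996} proved that
the critical mean degree tends to one as $d\to\infty$. Heydenreich, van der
Hofstad, Last, and Matzke~\cite{HHLM} developed a lace expansion that gives
the triangle condition in high dimension. Dickson and Heydenreich~\cite{DH}
used it to expand the critical intensity. These are infinite-volume
results. On compact manifolds, Dubin, Gorski, and Michelen~\cite{DGM}
describe the giant component above the critical point.

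For bond percolation on finite transitive graphs, Borgs, Chayes, van der
Hofstad, Slade, and Spencer~\cite{BCHSS} obtained the exponent $2/3$ under a
triangle condition. Aldous's limit was proved for the hypercube by
Blanc-Renaudie, Broutin, and Nachmias~\cite{BBN}, and for high-dimensional
discrete tori by Blanc-Renaudie and Nachmias~\cite{BN}. The latter paper is
the closest to ours, and in its setting it also identifies the constants.
From these two papers we take the plan of comparing large subcritical
components with a multiplicative coalescent. The insight that merging
drives the matrix of contacts towards rank one is from~\cite{BN}, where it
is implemented by rounds of sprinkling and relies on earlier lattice
estimates. We use a supermartingale and a concentration argument instead.

Our subcritical estimates start from two differential inequalities that go
back to Aizenman and Newman~\cite{AN}. Duminil-Copin, Markar, Panis, and
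Slade~\cite{DMPS} showed that on $\mathbb Z^d$ such inequalities can replace
the lace expansion, if one accepts a small loss in an exponent. We follow
that principle. Our implementation is an operator comparison, which needs
neither translations nor constants depending on the dimension.

\subsection{Proof strategy and organization}

Section~\ref{sec:geometry} bounds the cycle excess of the sphere. After
that section we work with a general homogeneous model and a Poisson sample.

In Section~\ref{sec:subcritical} we show that the two-point function
satisfies a Riccati inequality for operators. This controls its spectrum
until the mean component size is a small multiple of $n^{1/3}$.

Two components merge when a new point lands next to both. In
Section~\ref{sec:structure} we prove that the volume of this contact region
is asymptotically a constant times the product of their sizes. The spectral
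bound gives this only up to a small fixed error. A supermartingale removes
the error with probability at least one half, and concentration removes it
altogether.

Section~\ref{sec:consequences} applies Aldous's convergence criterion and
returns to a fixed sample size. Throughout, $c$ and $C$ denote positive
absolute constants, and subscripts indicate any further dependence.

\section{Short cycles in every dimension}\label{sec:geometry}

For a homogeneous model put $V=1/p$ and $\nu=V\mu$, so that every
neighborhood has $\nu$-measure one. Integrals over $X$ are taken against
$\nu$. Products and powers of kernels are operator products on $L^2(\nu)$,
and $\odot$ denotes the pointwise product. Between kernels, $\le$ is the
pointwise order and $\preceq$ is the order of quadratic forms.

The kernel $D(x,y)=\one\{x\sim y\}$ is symmetric and stochastic. Condition
\eqref{eq:cycle} says that
\begin{equation}\label{eq:return}
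 D^m(x,x)=V^{-1}\tr D^m\le V^{-1}+\beta m^{-7},\qquad m\ge3.
\end{equation}
The \emph{clustering coefficient} is
$q=D^3(x,x)=\Pp\{X_2\sim X_3\mid X_1\sim X_2,\ X_1\sim X_3\}$.

For the rest of this section $X=\mathbb S^{N}$, where $N=d-1\ge2$, and
$p\le1/2$. Write $\omega=\cos r$, and let $F(\phi)$ be the $\mu$-measure of a
cap of angular radius $\phi$. It is proportional to
$\int_0^\phi\sin^{N-1}s\,ds$. We use the standard estimates
\begin{equation}\label{eq:cap}
 \Bigl(\frac\phi r\Bigr)^N\le\frac{F(\phi)}p
 \le\Bigl(\frac{\sin\phi}{\sin r}\Bigr)^N\quad(\phi\le r),
 \qquad p\le\sin^Nr,\qquad p\asymp\frac{\sin^Nr}{1+\omega\sqrt N}.
\end{equation}
The first inequality follows from concavity of the sine. For the others
see~\cite[Appendix~A]{Hu}.

\begin{lemma}[The clustering coefficient]\label{lem:clustering}
We have $p\le q\le C(e^{-cd}+p^c)$, and $D^m(x,x)\le q$ for all $m\ge3$.
Suppose that $np\to1$. If $\liminf d/\log n>c_*$, then $qn^{1/3}\to0$ and
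$r$ is bounded away from zero. If $\limsup d/\log n<c_*$, then
$qn^{1/3}\to\infty$.
\end{lemma}

\begin{proof}
Let $Q(\phi)=D^2(x,y)$ for points at angle $\phi$. This overlap is
nonincreasing in $\phi$. Indeed, conditionally on the length of the
projection onto the plane of $x$ and $y$, the two caps become arcs of equal
length. Since $0\le D^2\le1$ and $\int D^2(x,y)\,dy=1$, moving all this mass
into the cap about $x$ gives
\[
 p\le D^4(x,x)=\int D^2(x,y)^2\,dy\le\int D(x,y)D^2(x,y)\,dy=q.
\]
The spectrum of $D$ lies in $[-1,1]$, so $D^m(x,x)\le D^4(x,x)$ for $m\ge4$.

As in~\cite{Hu}, for $\phi\le r$ the intersection of the two caps lies in
the cap about their midpoint whose radius has cosine $\omega/\cos(\phi/2)$.
By \eqref{eq:cap},
\begin{equation}\label{eq:overlap}
 Q(\phi)\le\bigl(1-\tan^2(\phi/2)\cot^2r\bigr)^{N/2}.
\end{equation}
Hence $q\le F(r/2)/p+Q(r/2)\le2^{-N/2}+e^{-N\omega^2/32}$. If
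$\omega^2\le1/2$, then \eqref{eq:cap} gives $p\ge ce^{-2N\omega^2}$. The
bound $q\le C(e^{-cd}+p^c)$ follows in both cases.

Now let $np\to1$, and pass to a subsequence on which
$d/\log n\to\ell\in[0,\infty]$. If $\ell=0$, then
$q\ge(F(r/2)/p)^2\ge4^{-N}=n^{-o(1)}$. If $\ell>0$, then \eqref{eq:cap} gives
$\sin^Nr=n^{-1+o(1)}$ and $1-\omega^2\to e^{-2/\ell}$. Set
\[
 g=\Bigl(\frac{1+2\omega}{(1+\omega)^2}\Bigr)^{N/2}.
\]
For $z=\cos\phi\ge\omega$, the bounds \eqref{eq:cap} and \eqref{eq:overlap}
yield
\[
 Q(\phi)\frac{F(\phi)}p
 \le\Bigl(\frac{(1-z)(1+z-2\omega^2)}{(1-\omega^2)^2}\Bigr)^{N/2}\le g,
\]
because the numerator decreases for $z\ge\omega^2$. For a uniform point of
the cap, $F(\phi)/p$ is uniform on $[0,1]$. Thus
$q\le\int_0^1\min(1,g/v)\,dv=g\log(e/g)$.

The three inner products of $X_1,X_2,X_3$ have density proportional to
$\det^{(d-4)/2}$, where $\det\le1$ is their Gram determinant. The
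normalizing factor is therefore at least $1/8$. When $\ell<\infty$,
integration over $[\omega,\omega+1/d]^3$ gives
$p^2q\ge c_\ell d^{-3}((1-\omega)^2(1+2\omega))^{N/2}$, and so
$q\ge c_\ell d^{-3}g$.

Consequently $q=n^{-\vartheta+o(1)}$, where $\vartheta$ is the limit of
$\log\bigl((1+2\omega)/(1+\omega)^2\bigr)/\log(1-\omega^2)$. For
$\ell=\infty$ this limit is $1$. For finite $\ell$, the sign of
$\vartheta-1/3$ is that of
\[
 f(\omega)=7\log(1+\omega)+\log(1-\omega)-3\log(1+2\omega)
\]
at the limiting value of $\omega$. We have $f(0)=0$ and $f(1-)=-\infty$, and
$f'$ has the sign of $4\omega-10\omega^2$. Thus $f$ has a single root
$\omega_*$ in $(0,1)$, and $\vartheta-1/3$ has the sign of $\ell-c_*$.
\end{proof}

\begin{lemma}[Cycle excess of the sphere]\label{lem:sphere}
For $d\ge33$ and $p\le1/2$ we have $\beta\le C\sqrt q$. If also
$r\ge r_0>0$, then $\beta\le C_{r_0}q$.
\end{lemma}

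\begin{lemma}[Cycle excess of a flat torus]\label{lem:torus}
Fix $d\ge15$ and a norm on $\mathbb R^d$. On $\mathbb R^d/\mathbb Z^d$,
\[
 \limsup_{p\to0}\beta\le\sup_{m\ge3}m^7(e/m)^{d/2}.
\]
\end{lemma}

These two lemmas are proved in Appendix~\ref{app:cycles}.

\section{Uniform control of the subcritical phase}\label{sec:subcritical}

\subsection{The Poisson sample}

Fix a homogeneous model. Let points arrive according to a Poisson process
of intensity $\nu\otimes d\lambda$, and let $\eta=\eta_\lambda$ be the set of
points present at time $\lambda$. Thus $\lambda$ is the mean degree. For a
finite set $A$, let $U(A)$ be the set of points of $X$ adjacent to some point
of $A$. Then $\nu(U(A))\le|A|$.

Let $\cC(x)$ be the component of $x$ in $\eta\cup\{x\}$. Write $x\lr y$ if
some path from $x$ to $y$ has all its interior vertices in $\eta$; this means
that $y\in U(\cC(x))$. Set
\[
 \tau(x,y)=\Pp\{x\lr y\},\qquad \chi=\int\tau(x,y)\,dy,\qquad
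 G=I+\lambda\tau,\qquad P_m=\tau^m(x,x)=V^{-1}\tr\tau^m,
\]
where $m\ge2$. By invariance, $\chi$ and $P_m$ do not depend on $x$. At
$\lambda=0$ we have $\tau=D$ and $\chi=1$. Conditioning on $|\eta|$ shows
that $\tau$ is smooth in $\lambda$ in the supremum norm. In this section a
prime on a function of $\lambda$ denotes its derivative.

We use the Mecke formula and the identity
$(\E f(\eta))'=\int\E[f(\eta\cup\{z\})-f(\eta)]\,dz$;
see~\cite[Chapters~4 and~19]{LP}. We also use the following standard
facts, which remain valid when points carry their arrival times.

\emph{The BK inequality.} The probability that increasing events have
disjoint witnesses in $\eta$ is at most the product of their
probabilities; compare~\cite{HHLM}. For a finite Poisson process this
follows from the discrete inequality, on realizing $\eta$ as a thinning of
a process whose intensity tends to infinity. As in~\cite{AN}, it gives the
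tree bounds
\begin{gather}
 \Pp\{x\lr y,\ x\lr z\}\le\int G(x,w)\tau(w,y)\tau(w,z)\,dw,
 \label{eq:tree}\\
 \E|\cC(x)|^j\le C_j(1+\lambda\chi)^{2j-1},\qquad C_2=1.
 \label{eq:tree-moments}
\end{gather}

\emph{Domination.} Given $\cC(x)$, the remaining points form a Poisson
process outside $U(\cC(x))$. By the Mecke formula, the same holds inside
the expectation of a sum over distinct components $A_1,\ldots,A_k$, with
excluded region $U(A_1\cup\cdots\cup A_k)$. An increasing function of the
remaining points therefore has conditional mean at most its mean under an
independent copy of $\eta$. Most often the function will be
\begin{equation}\label{eq:attached}
 \sum_{B:\,z\in U(B)}|B|=|\cC(z)|-1,\qquad\text{with mean }\lambda\chi,
\end{equation}
where $B$ ranges over the components of $\eta$.

\begin{lemma}[Differential inequalities]\label{lem:differential}
With $H=\tau\odot\tau^2$, we have $\tau'\ge0$ and
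$\tau^2-GHG\le\tau'\le\tau^2$. Consequently,
\begin{equation}\label{eq:differential}
 \chi^2-P_3(1+\lambda\chi)^2\le\chi'\le\chi^2-q,\qquad
 P_m'\le mP_{m+1},\qquad
 \bigl(\sqrt{P_{2j}}\bigr)'\le j\sqrt{P_{2j+2}}.
\end{equation}
\end{lemma}

\begin{proof}
We have $\tau'(x,y)=\int\Pp\{x\lr z,\ z\lr y,\ x\not\lr y\}\,dz$. Let
$S=U(\cC(x))$, and let $\tilde\eta$ be an independent copy of $\eta$. The
integrand equals
\[
 \Pp\{z\in S,\ y\notin S,\ z\lr y\text{ in }\tilde\eta\setminus S\}
 \le\Pp\{z\in S,\ z\lr y\text{ in }\tilde\eta\}=\tau(x,z)\tau(z,y).
\]
If the second event holds and the first fails, then either $y\in S$, or a
point $v\in\tilde\eta\cap S$ lies on a self-avoiding path from $z$ to $y$.
By the Mecke formula and BK, the difference of the two probabilities is at
most $\int\Pp\{z,v\in S\}\tau(z,v)G(v,y)\,dv$. Inserting \eqref{eq:tree} and
integrating over $z$ gives $GHG(x,y)$.

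The row integrals of $H$ equal $P_3$, which proves the lower bound on
$\chi'$. For the upper bound, $\tau'$ vanishes on adjacent pairs, and
$\int D(x,y)\tau^2(x,y)\,dy\ge q$. Finally,
$P_m'=mV^{-1}\tr(\tau'\tau^{m-1})\le mP_{m+1}$, and
$P_{2j+1}^2\le P_{2j}P_{2j+2}$ by Cauchy--Schwarz.
\end{proof}

The next lemma is a Poisson form of an inequality of O'Donnell and
Servedio~\cite{OS}; see~\cite{DM} for such arguments in percolation.

\begin{lemma}[An exploration bound]\label{lem:exploration}
Let $k\in\{1,2,\ldots,\infty\}$ and $Y=|\cC(x)|\wedge k$. Then
$\lambda\,((\E Y)')^2\le\E Y\;\E Y^2$.
\end{lemma}

\begin{proof}
Explore $\cC(x)$ one vertex at a time, each time revealing $\eta$ in the
unexplored part of that vertex's neighborhood. Stop after $Y$ steps. The
revealed region $S$ satisfies $\nu(S)\le Y$. Differentiating the likelihood
of the exploration gives $\lambda(\E Y)'=\E[YM]$, where
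$M=|\eta\cap S|-\lambda\nu(S)$. The variable $M$ is the final value of a
martingale with centered Poisson increments, so
$\E M^2=\lambda\E\nu(S)$. Apply Cauchy--Schwarz.
\end{proof}

\subsection{An operator comparison}

\begin{proposition}\label{prop:subcritical}
For each $\eps\in(0,1/100]$ there is $\beta_0\in(0,1)$ with the following
property. If $\beta\le\beta_0$, then $\chi(\lambda_0)^3=\beta_0V$ for some
$\lambda_0\le1+\eps$, and on $[0,\lambda_0]$,
\begin{equation}\label{eq:polygons}
 P_2\le4,\qquad
 9P_3\le\min\{\eps,\,C_\eps(\beta+\chi^3/V)\},\qquad
 \sqrt{P_4}\le C_\eps\sqrt\beta+(1+4\eps)\frac{\chi^2}{\sqrt V}.
\end{equation}
\end{proposition}

\begin{proof}
We choose $\delta$ small in terms of $\eps$, and then $\beta_0$ small in
terms of $\delta$. Note that $V\ge1/\beta\ge1/\beta_0$. Work on the interval
of $\lambda\in[0,2]$ for which $\chi^3\le\beta_0V$, and consider the bounds
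\begin{equation}\label{eq:bootstrap}
 P_3\le\delta,\qquad P_6\le\delta\chi+2\chi^6/V.
\end{equation}
They hold strictly at $\lambda=0$, where $P_2=1$ and $P_m\le2\beta$ for
$m\ge3$. We assume them up to some value of $\lambda$ and prove that they are
strict there. By continuity they then hold on the whole interval.

By \eqref{eq:differential} and \eqref{eq:bootstrap},
$\chi^2/(1+\eps)\le\chi'\le\chi^2$. In particular $\lambda\le1+\eps$, so the
interval will end at a point where $\chi^3=\beta_0V$. We may use $\chi$ as
the variable of integration. Integrating the last inequality of
\eqref{eq:differential} for $j=2$ and then for $j=1$ gives
\begin{equation}\label{eq:rough}
 \sqrt{P_4}\le C\bigl(\sqrt\delta+\chi^2/\sqrt V\bigr),\qquad P_2\le4.
\end{equation}

\medskip\noindent
\emph{Step 1: Dirichlet forms.}
For a symmetric invariant kernel $K\ge0$ with row integral $k$, put
$L_K=kI-K$. For a continuous function $f$, define
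\[
 \psi(x,y)=\int_\Gamma(f(gx)-f(gy))^2\,dg,\qquad
 [K]=\int K(x,y)\psi(x,y)\,dy,
\]
using Haar probability measure. By invariance,
$\langle f,L_Kf\rangle=\frac V2[K]$. Moreover, $\sqrt\psi$ is an invariant
pseudometric. The triangle inequality across the three factors of $GHG$,
with $\lambda\le2$ and $1+\lambda\chi\le3\chi$, gives
\begin{equation}\label{eq:error-form}
 L_{GHG}\preceq36\delta\chi L_\tau+27\chi^2L_H.
\end{equation}

Let $\mathcal N(h)$ count the eigenvalues of $L_D$ in $[0,h]$ on the
orthogonal complement of the constants. Applying \eqref{eq:return} with an
even $m\in[1/h,1/h+2]$ gives
\begin{equation}\label{eq:counting}
 \mathcal N(h)\le C\beta Vh^7,\qquad 0<h\le1/4.
\end{equation}
We claim that
\begin{equation}\label{eq:H-form}
 L_H\preceq C\sqrt\delta\,\chi^{6/7}L_D.
\end{equation}
Suppose first that $\chi^6>V$. By \eqref{eq:counting},
$\mathcal N(V^{-1/7})=0$, so $\chi^{6/7}L_D\succeq I$ on the complement of the
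constants. Since $L_H\preceq2\delta I$ and $L_H$ annihilates constants, the
claim follows.

Now suppose that $\chi^6\le V$. Then $P_4\le C\delta$ and $P_6\le3\chi$. Put
$F=D\odot\psi$. On a self-avoiding path from $x$ to $y$, the quantity
$\psi(x,y)$ is at most the number of edges times the sum of $\psi$ over the
edges. The number of edges is one more than the number of interior
vertices. Marking an edge, and possibly an interior vertex before or after
it, we obtain from BK
\[
 \tau\odot\psi\le GFG+\lambda\tau GFG+\lambda GFG\tau\le G^2FG+GFG^2.
\]
By cyclicity of the trace,
\[
 [H]=V^{-1}\tr\bigl(\tau^2(\tau\odot\psi)\bigr)
 \le2\int(\tau^2G^3)(x,y)F(x,y)\,dy.
\]
Since $\tau\le D+\lambda D\tau$, $D\le\tau$, and
$\tau^{i+j}(x,y)\le\sqrt{P_{2i}P_{2j}}$ for $i,j\ge1$, we have pointwise
\[
 \tau^2G^3\le D^2+C(\tau^3+\tau^4+\tau^5)\le D^2+C\sqrt{\delta\chi}.
\]
To handle $D^2$, note that $D^2\odot\psi\le2(FD+DF)\le4[D]$. Hence
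\[
 \int D^2(x,y)F(x,y)\,dy
 \le2\sqrt{[D]}\int D(x,y)\sqrt{\psi(x,y)D^2(x,y)}\,dy
 \le2\sqrt q\,[D].
\]
As $q\le2\beta$, this gives $[H]\le C\sqrt{\delta\chi}\,[D]$ and proves
\eqref{eq:H-form}.

\medskip\noindent
\emph{Step 2: a Riccati inequality.}
Set
\[
 \gamma=1-\eps,\qquad Q=\chi^\gamma L_D,\qquad
 J=\gamma Q(I+Q)^{-1},\qquad M=I-\tau/\chi.
\]
We know that $L_H\preceq C\sqrt\delta\,Q$ and $L_H\preceq2\delta I$. Split a
function into its parts in the spectral subspaces $\{Q\le1\}$ and
$\{Q>1\}$, and use one bound on each part. This gives
$L_H\preceq C\sqrt\delta\,J$. For small $\delta$ we therefore have
$27L_H\preceq(1-36\delta-\gamma)J$.

Next, $M'=(L_{\tau'}-\chi'M)/\chi$ and $L_{\tau^2}=\chi^2(2M-M^2)$.
Lemma~\ref{lem:differential} gives $L_{\tau'}\succeq L_{\tau^2}-L_{GHG}$.
Using \eqref{eq:error-form} and $\chi'\le\chi^2$, we find
\begin{align*}
 M'&\succeq\chi\bigl((1-36\delta)M-M^2-27L_H\bigr),\\
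 J'=\frac{\chi'}\chi(\gamma J-J^2)
 &\preceq\chi\bigl((1-36\delta)J-J^2-27L_H\bigr).
\end{align*}
Thus $Y=M-J$ satisfies $Y'\succeq BY+YB$, where
$B=\frac\chi2((1-36\delta)I-M-J)$. Let $R$ be the invertible solution of
$R'=-BR$, $R(0)=I$. Then $(R^*YR)'\succeq0$. Since
$M(0)=L_D\succeq J(0)$, we conclude that $M\succeq J$. In particular,
\begin{equation}\label{eq:infrared}
 \tau\preceq\chi\bigl(\eps I+(I+\chi^\gamma L_D)^{-1}\bigr).
\end{equation}

\medskip\noindent
\emph{Step 3: improving the bounds.}
By \eqref{eq:infrared} and the min--max principle, at most
$1+\mathcal N(\eps^{-1}\chi^{-\gamma})$ eigenvalues of $\tau$ exceed
$2\eps\chi$. None exceeds $\chi$. If $\chi^\gamma\ge4/\eps$, then
\eqref{eq:counting} and $7\gamma\ge6$ give
\begin{equation}\label{eq:heptagon}
 P_7\le2\eps\chi P_6+\chi^7/V+C_\eps\beta\chi.
\end{equation}
This also holds if $\chi^\gamma<4/\eps$. Indeed, $P_7\le\chi P_6$ always, so
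$dP_6/d\chi\le7P_6/\chi$ and $P_6\le2\beta\chi^7$. From \eqref{eq:heptagon},
\[
 \frac{dP_6}{d\chi}
 \le13\eps\frac{P_6}\chi+6(1+\eps)\frac{\chi^5}V+\frac{C_\eps\beta}\chi.
\]
Multiplying by $\chi^{-13\eps}$ and integrating yields
\[
 P_6\le C_\eps\beta\chi+(1+4\eps)\chi^6/V.
\]
Integrating $(\sqrt{P_4})'\le2\sqrt{P_6}$ now proves the last bound in
\eqref{eq:polygons}. Integrating $P_3'\le3P_4$ then gives
$P_3\le C_\eps(\beta+\chi^3/V)\le2C_\eps\beta_0$. For small $\beta_0$, both
inequalities in \eqref{eq:bootstrap} are strict.
\end{proof}

On $[0,\lambda_0]$, the proposition and \eqref{eq:differential} give
\begin{equation}\label{eq:mean-field}
 0\le1-\frac{\chi'}{\chi^2}\le\min\{\eps,\,C_\eps(\beta+\chi^3/V)\},
 \qquad
 0\le\lambda-1+\frac1\chi\le C_\eps(\beta+\chi^2/V),
\end{equation}
the second estimate being the integral of the first.

\section{Multiplicative structure of the contacts between components}
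\label{sec:structure}

Consider a sequence of models with $\beta\le\beta_0$ and $V\to\infty$.
The symbol $o(1)$ refers to this limit, with the other parameters fixed.
The absolute constant $\eps$ will be chosen in Lemma~\ref{lem:positive}.
Set
\[
 u=V^{1/3},\qquad \lambda_t=\lambda_0+t/u,\qquad \xi(t)=\chi(\lambda_t)/u.
\]
From now on, \emph{time $t$} refers to the sample $\eta_{\lambda_t}$. We have
$\xi(0)=\beta_0^{1/3}$. For fixed $t\le0$, \eqref{eq:mean-field} gives
\begin{equation}\label{eq:xi}
 (1-\eps)|t|\le\frac1{\xi(t)}-\frac1{\xi(0)}\le|t|,\qquad
 1-o(1)\le\lambda_t\le1+\eps.
\end{equation}
For distinct components $A,B$, define
\[
 m_A=\frac{|A|}{u^2},\qquad w_{AB}=\frac{\nu(U(A)\cap U(B))}u,\qquad
 \sigma_j=\sum_Am_A^j.
\]
New points join $A$ to $B$ at rate $w_{AB}$. Sums over $A\ne B$ are over
ordered pairs. We measure the distance from multiplicative rates at time
$t$ by
\[
 e_t(\kappa)=\E\sum_{A\ne B}m_Am_B\,|w_{AB}-\kappa m_Am_B|.
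\]

\begin{theorem}[Multiplicative contacts]\label{thm:contacts}
Every such sequence of models has a subsequence and a constant
$\kappa\ge0$ along which $e_t(\kappa)\to0$ for every $t\le0$.
\end{theorem}

The proof has four parts.
\begin{enumerate}
\item For large components, $w_{AB}$ is close to $m_Am_B$, up to a small
error that does not tend to zero.
\item The large components evolve almost as a finite coalescent.
\item With probability at least one half, this coalescent reduces the
error below any prescribed level.
\item Concentration turns this into a bound in expectation, which we carry
forward in time from $-\infty$.
\end{enumerate}

\subsection{Moments and a first approximation}

By the Mecke formula, $\E\sigma_j=\lambda u^{3-2j}\E|\cC(x)|^{j-1}$. Thus,
for $\lambda\le2$,
\begin{equation}\label{eq:moments}
 \E\sigma_2=\lambda^2\xi+\lambda/u,\qquad
 \E\sigma_j\le C_j\xi^{2j-3},\qquad
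 \Var\sigma_j\le\E\sigma_{2j}\qquad(j\ge2).
\end{equation}
The variance bound follows from domination. More generally, the expected
sum of $\prod_im_{A_i}^{j_i}$ over distinct components $A_i$ is at most
$\prod_i\E\sigma_{j_i}$.

Inserting $z$ changes $\sum_A|A|^2$ by $(1+\sum|A|)^2-\sum|A|^2$, where the
last two sums are over the components adjacent to $z$. Comparison with
the derivative of $\E\sum_A|A|^2=V(\lambda+\lambda^2\chi)$ gives the identity
\begin{equation}\label{eq:cross}
 \E\sum_{A\ne B}m_Am_Bw_{AB}=\lambda^2\chi'/u^2.
\end{equation}

Fix $\theta>0$, and call a component \emph{large} if $m_A\ge\theta$ and
\emph{small} otherwise.

\begin{lemma}[Small components]\label{lem:small}
At a fixed time $t\le0$, for all sufficiently large $V$,
\[
 \E\sum_{A\text{ small}}m_A^2\le C\sqrt\theta,\qquad
 \E\sum_{A\text{ small}}\ \sum_{B\ne A}m_Am_Bw_{AB}\le C\sqrt\theta\,\xi.
\]
\end{lemma}

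\begin{proof}
Let $k=\lceil\theta u^2\rceil$ and $Y=|\cC(x)|\wedge k$. By
Lemma~\ref{lem:exploration}, $(\log\E Y)'\le\sqrt{k/\lambda}$. Hence
$\E Y\le C\chi(\lambda_t-k^{-1/2})\le C\sqrt k$, using
\eqref{eq:mean-field}. The first sum has mean at most $\lambda\E Y/u$. For
the second, condition on $A$ and integrate \eqref{eq:attached} over
$z\in U(A)$.
\end{proof}

\begin{lemma}[Approximate rank one]\label{lem:approximate}
At a fixed time $t\le0$,
\[
 \E\sum_{A\ne B\text{ large}}(w_{AB}-m_Am_B)^2
 \le C\eps\,\xi^2+C\sqrt\theta\,\xi+o(1),
\]
where $C$ does not depend on $\eps$. Moreover,
$\E\sum_{A\ne B\text{ large}}w_{AB}^2\le(1+C\eps)\xi^2+o(1)$.
\end{lemma}

\begin{proof}
We begin with the second assertion. Fix $y,z\in X$. Call a set of sample
points a \emph{link} if it is connected, has at least $\theta u^2$ points,
and contains a neighbor of $y$ and a neighbor of $z$. Let $\varrho(y,z)$ be
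the probability that a link exists. By \eqref{eq:attached},
$\varrho\le\lambda\chi/(\theta u^2)=o(1)$. The maximal number of disjoint
links is increasing, and by BK its mean is at most $\varrho/(1-\varrho)$.
By domination, the expected number of ordered pairs of distinct components
that are both links is at most $(\varrho/(1-\varrho))^2$. Integrating over
$y$ and $z$ gives
\begin{equation}\label{eq:links}
 \E\sum_{A\ne B\text{ large}}w_{AB}^2
 \le(1+o(1))\,u^{-2}\|\varrho\|_{\HS}^2,
\end{equation}
where $\|\cdot\|_{\HS}$ is the Hilbert--Schmidt norm.

Let $\lambda_-=\lambda-u^{-3/4}$, and mark quantities at this intensity by a
minus sign. Suppose that $y\lr z$ in $\eta_{\lambda_-}$, and fix such a path.
Every vertex of the component of $y$ at intensity $\lambda$ is joined to $y$
or to an interior vertex of this path by an otherwise disjoint path,
possibly of length zero. Markov's inequality and BK therefore give
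\[
 \varrho\le(\tau-\tau_-)
 +\frac{1+\lambda\chi}{\theta u^2}\,(\tau_-+\lambda_-\tau_-^2).
\]
We have $\chi_-\le2u^{3/4}$. By \eqref{eq:polygons}, the second term has
Hilbert--Schmidt norm $O(u^{1/2})$. For the first,
\[
 \|\tau-\tau_-\|_{\HS}\le\int_{\lambda_-}^\lambda\sqrt{VP_4}
 \le C_\eps u^{3/4}+(1+4\eps)\int_{\lambda_-}^\lambda\chi^2
 \le o(u)+\frac{1+4\eps}{1-\eps}\,\chi.
\]
With \eqref{eq:links}, this proves the second assertion.

By \eqref{eq:cross} and Lemma~\ref{lem:small}, the sum of $m_Am_Bw_{AB}$ over
large pairs has mean at least $(1-\eps)\xi^2-C\sqrt\theta\,\xi-o(1)$. The sum
of $m_A^2m_B^2$ has mean at most $(\E\sigma_2)^2\le(1+\eps)^4\xi^2+o(1)$.
Expanding the square completes the proof.
\end{proof}

\subsection{The skeleton of large components}

A \emph{weighted coalescent} consists of finitely many particles with masses
$m_i>0$ and symmetric rates $w_{ij}\ge0$ for $i\ne j$. Each unordered pair
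merges at rate $w_{ij}$. When it does, the two masses are added, and so are
the rates to every third particle. Equivalently, the pairs of initial
particles carry independent exponential clocks. The multiplicative
coalescent is the case $w_{ij}=m_im_j$.

Fix $s\le0$, and call the large components at time $s$ \emph{blocks}. Join
two blocks when a later point is adjacent to both. The resulting unions of
blocks are \emph{groups}, and we call this process the \emph{skeleton}. Each
group lies inside one component. Let $T\subseteq X$ be the set of points
adjacent to at least three blocks. For distinct groups $i,j$ put
\[
 \hat m_i=|i|/u^2,\qquad
 \hat w_{ij}=\nu\bigl((U(i)\cap U(j))\setminus T\bigr)/u,\qquad
 \hat\sigma_2=\sum_i\hat m_i^2.
\]
Let $\mathbf m$ and $\hat{\mathbf m}$ be the decreasing sequences of component
masses and group masses. The partial sums of $\mathbf m$ dominate those of
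$\hat{\mathbf m}$. Summation by parts gives
$\langle\mathbf m-\hat{\mathbf m},\hat{\mathbf m}\rangle\ge0$, and hence the
inequality of Aldous~\cite{Aldous}
\begin{equation}\label{eq:l2}
 \|\mathbf m-\hat{\mathbf m}\|^2\le\|\mathbf m\|^2-\|\hat{\mathbf m}\|^2.
\end{equation}
The same argument compares the components of any graph and a subgraph.

For a vertex $v$, let $\hat\cC(v)$ be its group, or the empty set if $v$ is
in no block. For $v,v'$ in different components, let $w(v,v')$ be the rate
between their components. Let $\hat w(v,v')\le w(v,v')$ be the rate between
their groups, or zero if either is empty. We call a random quantity
\emph{negligible} if it tends to zero in probability when first
$V\to\infty$ and then $\theta\to0$.

\begin{lemma}[Approximation by the skeleton]\label{lem:skeleton}
Let $t=t_V\ge s$, with $t$ and $\xi(t)$ bounded.
\begin{enumerate}
\item With probability $1-o(1)$, the skeleton agrees on $[s,t]$ with a
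process that, given the sample at time $s$, is the weighted coalescent with
masses $\hat m$ and rates $\hat w$. At time $s$,
$\E\sum_{A\ne B\text{ large}}(w_{AB}-\hat w_{AB})=o(1)$.
\item At time $t$, the quantities
\[
 \sigma_2-\hat\sigma_2,\qquad \|\mathbf m-\hat{\mathbf m}\|,\qquad
 u^{-4}\sum_{v,v':\,\cC(v)\ne\cC(v')}\bigl(w(v,v')-\hat w(v,v')\bigr)
\]
are negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
By domination and \eqref{eq:attached}, summing over distinct blocks,
\[
 \E\sum_{A,B,B'}\nu\bigl(U(A)\cap U(B)\cap U(B')\bigr)
 \le V\Bigl(\frac{\lambda_s\chi(\lambda_s)}{\theta u^2}\Bigr)^3=O(1).
\]
This proves the second claim in (1). It also shows that, with probability
$1-o(1)$, no point arrives in $T$ during $[s,t]$. The contact regions of
different pairs of blocks are disjoint outside $T$. Arrivals in them are
therefore independent, and the rates $\hat w$ are additive. This proves (1).

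Call an ordered pair $(v,v')$ \emph{missed} if
$v'\in\cC(v)\setminus\hat\cC(v)$. Let $f(\lambda)=u^4\E(\sigma_2-\hat\sigma_2)$
be the expected number of missed pairs. Conditioning on $\cC(v)$ and its
arrival times, and using \eqref{eq:attached}, we get
\begin{equation}\label{eq:missed}
 \E\sum_{v,v':\,\cC(v)\ne\cC(v')}
 \nu\bigl(U(\cC(v)\setminus\hat\cC(v))\cap U(\cC(v'))\bigr)
 \le\lambda\chi f.
\end{equation}
A new point $z$ belongs to $2|\cC(z)|-1$ missed pairs. For any other newly
missed pair, $z$ lies in the region in \eqref{eq:missed} for $(v,v')$ or for
$(v',v)$. Hence $f'\le V(1+2\lambda\chi)+2\lambda\chi f$. Initially
$f\le C\sqrt\theta\,u^4$ by Lemma~\ref{lem:small}. Since $\int\chi\,d\lambda$
is bounded on our interval, Gronwall's inequality gives
$f(\lambda_t)/u^4=O(\sqrt\theta)+o(1)$. With \eqref{eq:l2}, this deals with
the first two quantities in (2).

The part of the third quantity that comes from $T$ is at most
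$(\nu(T)/u)(\sigma_2(s)/\theta)^2$, which tends to zero in probability. By
\eqref{eq:missed}, the rest has mean at most $2\lambda\chi f/u^5$.
\end{proof}

\subsection{Rigidity of a weighted coalescent}

The next lemma shows that an error small compared with $1/h$ is likely to
stay under control for a time $h$, while the masses and rates may grow by a
large factor.

\begin{lemma}[Rigidity]\label{lem:rigidity}
Start a weighted coalescent with $\sum_{i\ne j}(w_{ij}-m_im_j)^2=\Phi_0$,
and let $h>0$. With probability at least $1-e^3h^2\Phi_0$, at time $h$ there
is $\alpha\ge0$ such that
\[
 \Bigl(\sum_{i\ne j}(w_{ij}-\alpha m_im_j)^2\Bigr)^{1/2}
 \le\frac2h+2\sqrt{\frac\alpha h}\,\|m\|.
\]
\end{lemma}

\begin{proof}
For any state define
\[
 \Phi=\min_{z,\rho}\Bigl\{\sum_{i\ne j}(w_{ij}-z_iz_j)^2
 +\frac1h\|z-\rho m\|^2\Bigr\},
\]
where $z$ is a real vector and $\rho\in\mathbb R$. The minimum is zero if
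there is at most one particle. Otherwise it is attained, since the sublevel
sets are bounded. Initially $\Phi\le\Phi_0$.

Fix a minimizer. Let $W$ and $R$ be the matrices with zero diagonal and
off-diagonal entries $w_{ij}$ and $w_{ij}-z_iz_j$. Put $g=z-\rho m$. The
first-order conditions are
\[
 Rz=\frac g{2h},\qquad \langle g,m\rangle=0,
 \qquad\text{so that}\qquad\langle g,z\rangle=\|g\|^2.
\]
After $i$ and $j$ merge, keep $\rho$ and give the new particle the value
$z_i+z_j$. This choice shows that $\Phi$ increases by at most
$4(R^2)_{ij}+2g_ig_j/h$. Since $W\preceq R+zz^{\mathsf T}$, the drift of $\Phi$
is at most
\[
 2\tr(WR^2)+\frac{\langle g,Wg\rangle}h
 \le2\tr R^3+2\|Rz\|^2+\frac{\langle g,Rg\rangle+\|g\|^4}h.
\]
If $\Phi\le h^{-2}$, then $\|R\|_{\HS}\le1/h$ and $\|g\|^2\le1/h$. The drift is
then at most
\[
 \frac2h\|R\|_{\HS}^2+\frac5{2h^2}\|g\|^2\le\frac3h\Phi.
\]
Thus $e^{-3t/h}\Phi(t)$, stopped when $\Phi$ first exceeds $h^{-2}$, is a
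supermartingale. The probability of stopping by time $h$ is at most
$e^3h^2\Phi_0$. On the complementary event, take $\alpha=\rho^2$ at time $h$
and use
$zz^{\mathsf T}-\rho^2mm^{\mathsf T}
=\rho(gm^{\mathsf T}+mg^{\mathsf T})+gg^{\mathsf T}$.
\end{proof}

We transfer this to the graph, with the rates truncated. For
$\alpha,y\ge0$ let
\[
 \cD(\alpha,y)=\sum_{A\ne B}m_Am_B
 \bigl|(w_{AB}\wedge ym_Am_B)-(\alpha\wedge y)m_Am_B\bigr|.
\]

\begin{lemma}[Multiplicative rates with positive probability]
\label{lem:positive}
Suppose that $\eps$ is a sufficiently small absolute constant. Fix $t\le0$,
$K\ge1$, and $\zeta>0$. For all large $V$, with probability at least $1/2$,
there is $\alpha\ge0$ such that $\cD(\alpha,y)\le\zeta$ at time $t$ for all
$y\in[0,K]$.
\end{lemma}

\begin{proof}
By \eqref{eq:moments}, $\sigma_2(t)\le20$ with probability at least $9/10$.
Choose $h$ so large that $40/h+2\cdot20^{3/2}\sqrt{K/h}\le\zeta/2$, and start
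the skeleton at $s=t-h$. By \eqref{eq:xi}, $h\xi(s)\le2$.
Lemmas~\ref{lem:approximate} and~\ref{lem:skeleton}(1) show that the
conclusion of Lemma~\ref{lem:rigidity} fails for the skeleton with
probability at most $C\eps+Ch\sqrt\theta+o(1)$. We fix $\eps$ so that this is
below $1/4$ for small $\theta$ and large $V$.

Define $\hat\cD$ from the skeleton in the same way as $\cD$. For $k\ge0$ we
have $|(k\wedge y)-(\alpha\wedge y)|\le\min(1,y/\alpha)|k-\alpha|$, with the
factor read as $1$ if $\alpha=0$. On the two events above, Cauchy--Schwarz
therefore gives
\[
 \hat\cD(\alpha,y)\le2\hat\sigma_2/h+2\sqrt{y/h}\;\hat\sigma_2^{3/2}
 \le\zeta/2\qquad(y\le K).
\]
Now write $\cD$ as $u^{-4}$ times a sum over pairs of vertices in different
components. The summand is $1$-Lipschitz in the rate and $y$-Lipschitz in
the product of the masses, and it vanishes when both are zero. Hence
\[
 \cD(\alpha,y)\le\hat\cD(\alpha,y)
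 +u^{-4}\sum_{v,v'}\bigl(w(v,v')-\hat w(v,v')\bigr)
 +K(\sigma_2^2-\hat\sigma_2^2).
\]
The last two terms are negligible by Lemma~\ref{lem:skeleton}(2).
\end{proof}

From now on $\eps$ and $\beta_0$ are fixed absolute constants. In particular,
$\xi(t)\asymp1/|t|$ for $t\le-1$.

\subsection{Concentration and completion of the proof}

\begin{lemma}[A bound in expectation]\label{lem:expectation}
For each fixed $t\le-1$ there are deterministic numbers
$\kappa_t=\kappa_t(V)\in[0,C]$ such that
$e_t(\kappa_t)\le C|t|^{-5/2}+o(1)$.
\end{lemma}

\begin{proof}
For $y\ge0$ let
\[
 S_y=\sum_{A\ne B}m_Am_B(w_{AB}\wedge ym_Am_B)+y\sigma_4\le y\sigma_2^2.
\]
This is an increasing function of $\eta$. Indeed, it is $u^{-4}$ times a sum
over pairs of vertices. The contribution of a pair increases as their
components grow, and it becomes $ym_A^2$ when they lie in one component $A$.
In the expansion of $S_y^2$, the terms whose two factors share no component
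contribute at most $(\E S_y)^2$, by domination. Therefore
\[
 \Var S_y\le4y^2\,\E[\sigma_4\sigma_2^2]\le Cy^2\xi^7.
\]

Put $K=|t|^{1/2}$, $\varsigma=\E\sigma_2^2$, and
$\kappa=\E S_K/\varsigma\in[0,K]$. By the inequalities of Chebyshev and
Markov, with probability at least $3/4$,
\[
 |S_y-\E S_y|\le C\xi^3\quad(y=\kappa,K),\qquad
 |\sigma_2^2-\varsigma|\le C\xi^{7/2},\qquad \sigma_4\le C\xi^5.
\]
Some outcome satisfies both these bounds and the conclusion of
Lemma~\ref{lem:positive} with $\zeta=|t|^{-3}$. Evaluating $S_y$ at that
outcome gives
\[
 \E S_y=(\alpha\wedge y)\varsigma+O(\xi^3)\qquad(y=\kappa,K).
\]
For $y=K$ this says that $(\alpha\wedge K)\varsigma=\kappa\varsigma+O(\xi^3)$.
The case $y=\kappa$ then gives $\E S_\kappa=\kappa\varsigma+O(\xi^3)$. Using
$|x-x'|=x+x'-2(x\wedge x')$, we obtain
\[
 \E\,\cD(\kappa,K)\le\E\bigl[S_K+\kappa\sigma_2^2-2S_\kappa\bigr]=O(\xi^3).
\]

It remains to remove the truncation. For large pairs use
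$m_Am_B(w_{AB}-Km_Am_B)_+\le w_{AB}^2/K$ and Lemma~\ref{lem:approximate}. For
the other pairs use Lemma~\ref{lem:small}. With $\theta=|t|^{-4}$,
\[
 e_t(\kappa)\le C\xi^3+C\xi^2/K+C\sqrt\theta\,\xi+o(1)
 \le C|t|^{-5/2}+o(1).
\]
Finally, \eqref{eq:cross} gives $\E S_K\le C\xi^2$, while
$\varsigma\ge c\xi^2$. Thus $\kappa\le C$.
\end{proof}

\begin{lemma}[Propagation]\label{lem:propagation}
For fixed $s\le t\le0$ and $\kappa\ge0$,
\[
 e_t(\kappa)\le\bigl(\xi(t)/\xi(s)\bigr)^{9/4}e_s(\kappa)+o(1).
\]
\end{lemma}

\begin{proof}
Put $R(A,B)=\nu(U(A)\cap U(B))-\kappa|A||B|/V$ and
$f(\lambda)=\E\sum_{A\ne B}|A||B||R(A,B)|$, so that
$f(\lambda_t)=u^5e_t(\kappa)$. Insert a point $z$, and let $A_1,\ldots,A_l$ be
the components adjacent to it. They are replaced by $A^*=\cC(z)$. Let $n_y$
be the number of $i$ with $y\in U(A_i)$, and put
$\varphi(y)=D(z,y)+n_y(n_y-1)$. Then
$|\one_{U(A^*)}-\sum_i\one_{U(A_i)}|\le\varphi$. The sum defining $f$ therefore
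increases by at most
\[
 2\sum_B|B|\Bigl\{\sum_i(|A^*|-|A_i|)\,|R(A_i,B)|
 +|A^*|\Bigl(\int_{U(B)}\varphi+\frac{\kappa|B|}V\Bigr)\Bigr\},
\]
where $B$ ranges over the other components.

In the first term, condition on $A_i$ and $B$. The conditional mean of
$|A^*|-|A_i|$ is at most $1+\lambda\chi$, and $z$ ranges over a set of measure
at most $|A_i|$. In the second term, condition on $\cC(z)$ and use
\eqref{eq:attached}. Since $\int\varphi\ge1$, we get
\begin{equation}\label{eq:propagation}
 f'\le2(1+\lambda\chi)f+C_\kappa V\chi\;\E\Bigl[|\cC(z)|\int\varphi\Bigr].
\end{equation}

The variable $n_y$ is at most the number of sample points $v\sim z$ with
$v\lr y$. That number is increasing and has mean
$\lambda(D\tau)(z,y)\le\lambda\tau^2(z,y)$. By \eqref{eq:tree}, the components
adjacent to both $z$ and $y$ have expected total size at most
$C\chi\tau^2(z,y)$. For an ordered pair of such components, split $|\cC(z)|$
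into their two sizes and the remainder. Domination gives
\[
 \E\bigl[|\cC(z)|\,n_y(n_y-1)\bigr]\le C\chi\,(D\tau)(z,y)\,\tau^2(z,y).
\]
The integral over $y$ is at most $C\chi\sqrt{P_2P_4}\le Cu^{3/2}$, by
Cauchy--Schwarz and \eqref{eq:polygons}. The last term of
\eqref{eq:propagation} is thus $O(u^{11/2})$. Over an interval of length
$O(1/u)$ it contributes $o(u^5)$. Since
$2(1+\lambda\chi)\le\frac94\chi'/\chi$ for large $V$, Gronwall's inequality
finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:contacts}]
For $t\le0$, the function $e_t$ is Lipschitz in $\kappa$ with constant
$\E\sigma_2^2\le C$. Choose a subsequence on which $\kappa_s(V)$ converges, say
to $\bar\kappa_s$, for every negative integer $s$.
Lemmas~\ref{lem:expectation} and~\ref{lem:propagation} give, for
$s\le t\le0$,
\[
 \limsup_{V\to\infty}e_t(\bar\kappa_s)\le C|s|^{9/4}|s|^{-5/2}=C|s|^{-1/4}.
\]
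Let $\kappa$ be a limit point of $\bar\kappa_s$ as $s\to-\infty$.
\end{proof}

\section{Component sizes and the location of the window}
\label{sec:consequences}

We use the following results of Aldous~\cite{Aldous}. Start a multiplicative
coalescent from a finite vector $x$, write $s_j=\sum_ix_i^j$, and run it for
time $h$. If, along a sequence,
\begin{equation}\label{eq:aldous}
 s_3/s_2^3\to1,\qquad \max_ix_i/s_2\to0,\qquad h-1/s_2\to t,
\end{equation}
then the ordered masses converge in distribution in $\ell^2$ to
$\mathbf Z(t)$ \cite[Proposition~4]{Aldous}. The multiplicative coalescent has
the Feller property on $\ell^2$. The process $\mathbf Z$ is continuous in
probability, and $\E\|\mathbf Z(t)\|^2$ is finite and nondecreasing in $t$.
Its largest coordinate tends in probability to $0$ as $t\to-\infty$ and to
$\infty$ as $t\to+\infty$; see also~\cite{Luczak}.

\subsection{The limit for the Poisson sample}

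\begin{proposition}\label{prop:limit}
There is an absolute $\beta_*\in(0,\beta_0]$ such that every sequence of
models with $\beta\le\beta_*$ and $V\to\infty$ has a subsequence with the
following properties. The excess $\beta$ converges to some $\bar\beta$, and
$\xi(t)$ is bounded for every $t\in\mathbb R$. There are constants
$a,b=1+O(\bar\beta)$ and $t_c\in\mathbb R$ such that
\begin{equation}\label{eq:poisson-limit}
 a\,\mathbf m(t)\Rightarrow\mathbf Z\bigl((t-t_c)/b\bigr),
\end{equation}
jointly for any finite set of times $t$. Moreover,
$\lambda_{t_c}=1+O(\beta)+o(1/u)$.
\end{proposition}

\begin{proof}
Pass to a subsequence on which $\beta\to\bar\beta$ and
Theorem~\ref{thm:contacts} holds. We may also assume that $\E\sigma_2(s)$ and
$\E\sigma_3(s)$ converge for every negative integer $s$.

\medskip\noindent
\emph{Step 1: the constants.}
By \eqref{eq:cross} and \eqref{eq:moments}, at times $t\le0$,
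\begin{equation}\label{eq:kappa}
 \lambda^2\chi'/u^2=\kappa(\E\sigma_2)^2+O(\xi^5)+O(e_t(\kappa)).
\end{equation}
Let $V\to\infty$ and then $t\to-\infty$. Comparison with
\eqref{eq:mean-field} gives $\kappa=1+O(\bar\beta)$. For small $\beta_*$ we
thus have $\kappa\ge1/2$.

The left side of \eqref{eq:kappa} equals $\frac d{dt}\E\sigma_2+O(1/u)$.
Divide by $(\E\sigma_2)^2$ and integrate, using bounded convergence for the
last term. Since $\xi^3=O(|t|^{-3})$, there is a constant $t_c$ such that,
for negative integers $s$,
\begin{equation}\label{eq:tc}
 \frac1{\E\sigma_2(s)}=\kappa(t_c-s)+O(s^{-2})+o(1).
\end{equation}
If $\bar\beta>0$, then $\lambda_{t_c}=1+O(\beta)$ by \eqref{eq:mean-field}. If
$\bar\beta=0$, then $\kappa=1$ and $\E\sigma_2(s)=\xi(s)+o(1)$. In this case
\eqref{eq:mean-field} and \eqref{eq:tc} give
\[
 \lambda_{t_c}=\lambda_s+\frac{t_c-s}u
 =1+O(\beta)+\frac{O(s^{-2})+o(1)}u
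\]
for every $s$. This proves the last assertion of the proposition.

Lemma~\ref{lem:exploration} with $k=\infty$ and \eqref{eq:tree-moments} give
\[
 \frac{\lambda^3(\chi')^2}{1+\lambda\chi}\le\E|\cC(x)|^2\le(1+\lambda\chi)^3.
\]
Hence $\lim_V\E\sigma_3(s)/(\E\sigma_2(s))^3=1+O(\bar\beta+|s|^{-3})$. Choose
integers $s_k\to-\infty$ along which these limits converge, and call the
limit $a^3$. For small $\beta_*$ it is positive. Set $b=a^2/\kappa$.

\medskip\noindent
\emph{Step 2: convergence while $\xi$ is bounded.}
Let $t_V\to t$, and assume that $\xi(t_V)$ is bounded. Start the skeleton at
$s=s_k$. By Theorem~\ref{thm:contacts} and Lemma~\ref{lem:skeleton}(1), the
sum of $|\hat w_{AB}-\kappa m_Am_B|$ over pairs of blocks tends to zero in
probability. By coupling the exponential clocks, we can make the skeleton
agree with high probability with the coalescent of rates $\kappa m_Am_B$.
After multiplication of the masses by $a$, this is a multiplicative
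coalescent run for time $(t_V-s)/b$.

Choose $\theta_k\le|s_k|^{-10}$ so small that, for large $V$,
$\|\mathbf m-\hat{\mathbf m}\|\le1/k$ at time $t_V$ with probability at least
$1-1/k$. By \eqref{eq:moments} and Lemma~\ref{lem:small}, the blocks satisfy
\[
 \sum m_A^2=\E\sigma_2(s)+O_\Pp(|s|^{-5/2}),\quad
 \sum m_A^3=\E\sigma_3(s)+O_\Pp(|s|^{-9/2}),\quad
 \max m_A=O_\Pp(|s|^{-5/4}).
\]
Now let $k\to\infty$ slowly with $V$. Since $\E\sigma_2(s)\asymp1/|s|$, these
estimates and \eqref{eq:tc} show that the vector $(am_A)$ satisfies
\eqref{eq:aldous} in probability, with limiting time $(t-t_c)/b$. Thus
$a\,\mathbf m(t_V)\Rightarrow\mathbf Z((t-t_c)/b)$. For finitely many fixed
times, the same coupling and the Markov and Feller properties give joint
convergence.

\medskip\noindent
\emph{Step 3: $\xi(t)$ is bounded for every $t$.}
Suppose that it is unbounded for some $t>0$, and let $M>1$. Along a further
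subsequence there are times $t_V\in[0,t]$ with $\xi(t_V)=M$ and $t_V\to t'$.
By \eqref{eq:moments}, $\sigma_2(t_V)$ is bounded in $L^2$. Step~2 therefore
gives
\[
 M\le\lim\E\sigma_2(t_V)=a^{-2}\,\E\|\mathbf Z((t'-t_c)/b)\|^2
 \le a^{-2}\,\E\|\mathbf Z((t-t_c)/b)\|^2.
\]
This is false for large $M$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Work first along a subsequence given by Proposition~\ref{prop:limit}.
Suppose that $np=\lambda_{t_V}$ with $t_V\to t$. The Poisson sample at time
$t\pm\zeta$ has mean size $n\pm(\zeta+o(1))u^2$ and standard deviation
$O(u^{3/2})$. With high probability, the first $n$ points therefore lie
between these two samples. Since $\chi'\le\chi^2$, we have
$\E\sigma_2(t+\zeta)-\E\sigma_2(t-\zeta)=O(\zeta)$. By \eqref{eq:l2}, and
letting $\zeta\to0$, the distance between $u^{-2}\mathbf L$ and
$\mathbf m(t)$ tends to zero in probability. So \eqref{eq:poisson-limit}
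holds, jointly, for fixed sample sizes. Changing $\lambda_{t_c}$ by $o(1/u)$
gives a center $\lambda_c=1+O(\beta)$.

It remains to choose the parameters without reference to a subsequence.
Write $\mathbf L(n)$ for the component sizes on the first $n$ points. For a
model and a triple $(\lambda_c,a,b)\in[1-C\beta,1+C\beta]^3$, let $\Delta_k$ be
the largest Prokhorov distance between the laws of
\[
 \bigl(ap^{2/3}\mathbf L(n_i)\bigr)_{i\le k}\quad\text{and}\quad
 \bigl(\mathbf Z(t_i)\bigr)_{i\le k},\qquad
 t_i=\frac{n_ip-\lambda_c}{bp^{1/3}},
\]
over all $n_1,\ldots,n_k$ with $|t_i|\le k$. Put
$\Delta=\sum_k2^{-k}\Delta_k$. We have shown that every sequence of models
with $\beta\le\beta_*$ and $p\to0$ has a subsequence along which the infimum
of $\Delta$ over triples tends to zero. Hence this infimum tends to zero
along the whole sequence. Assign to each model a triple for which $\Delta$ is
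within $p$ of the infimum.

In the window, $p=(1+o(1))\lambda_c/n$. Replacing $(a,b)$ by
$(a\lambda_c^{2/3},b\lambda_c^{1/3})$, and adjusting $C$ and $\beta_*$, proves
(1) and (2). For (3), $L_1$ is nondecreasing in the sample size. Compare with
a sample size at a fixed position $t$ in the window, and let
$t\to-\infty$ or $t\to+\infty$.
\end{proof}

\begin{proof}[Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:torus}]
On the sphere, Lemmas~\ref{lem:clustering} and~\ref{lem:sphere} give
$\beta\le C(e^{-cd}+p^c)$. This is at most $\beta_*$ for $d\ge d_0$ and
$p\le p_0$. On the torus, the bound in Lemma~\ref{lem:torus} tends to zero as
$d\to\infty$, because $e<3$. In both cases Theorem~\ref{thm:general}
applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dimension}]
If $\liminf d/\log n>c_*$, then Lemmas~\ref{lem:clustering}
and~\ref{lem:sphere} give $\beta=O(q)=o(n^{-1/3})$. In
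Theorem~\ref{thm:general} we then have $a,b\to1$ and
$\lambda_c=1+o(n^{-1/3})$, so $t_n\to t$.

Suppose that $\limsup d/\log n<c_*$, so that $qn^{1/3}\to\infty$.
Inequality \eqref{eq:differential} needs no assumption on $\beta$, and it
gives $(1/\chi)'\ge-1+q/\chi^2$. In particular $\chi\le2$ on $[0,1/2]$, and so
\[
 1/\chi(\lambda)\ge1-\lambda+q/8\qquad(\lambda\ge1/2).
\]
At $\lambda=np+n^{-1/3}$ this gives $\chi=o(n^{1/3})$, and hence
$\E\sum_A|A|^2=o(n^{4/3})$. With high probability this Poisson sample contains
the first $n$ points. Markov's inequality completes the proof.
\end{proof}

\appendix
\section{Cycle densities on spheres and tori}\label{app:cycles}

\subsection{The sphere}

\begin{proof}[Proof of Lemma~\ref{lem:sphere}]
Here $N=d-1\ge32$. The spherical harmonics of degree $k$ form an eigenspace
of $D$ of dimension $h_k$, where $\sum_kh_kz^k=(1+z)(1-z)^{-N}$. By the
Funk--Hecke formula the eigenvalue is $\mu_k=\E\,y_k(\Theta)$. Here $\Theta$ is
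the angle between the center of a cap and a uniform point of it, and $y_k$
is the zonal harmonic. It satisfies $|y_k|\le1$ and
\[
 y''+(N-1)\cot\phi\;y'+\Lambda_ky=0,\qquad y(0)=1,\quad y'(0)=0,\qquad
 \Lambda_k=k(k+N-1).
\]

Let $k\ge1$, so that $\Lambda_k\ge N$, and put $v=\Lambda_k\phi^2/N$. The
equation gives
\[
 -y'(\phi)=\Lambda_k\int_0^\phi y(s)\frac{\sin^{N-1}s}{\sin^{N-1}\phi}\,ds,
 \qquad\text{where}\qquad
 \frac\phi N\le\int_0^\phi\frac{\sin^{N-1}s}{\sin^{N-1}\phi}\,ds
 \le\frac{\tan\phi}N.
\]
While $v\le1/2$, we have $\phi\le1$ and $|y'|\le2\Lambda_k\phi/N$. Hence
$y\ge1-v\ge1/2$. It follows that $-y'\ge\Lambda_k\phi/(2N)$ and $y\le1-v/4$.
Therefore
\[
 y^2+(y')^2/\Lambda_k\le1-v/4+4v/N\le1-v/8.
\]
By the differential equation, the left side is nonincreasing on
$[0,\pi/2]$. So $y(\phi)^2\le1-\frac18\min(v,1/2)$ on that whole interval.
By \eqref{eq:cap}, $\Pp\{\Theta\ge r/2\}\ge1/2$. We conclude that
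\begin{equation}\label{eq:eigenvalues}
 |\mu_k|\le\exp\bigl(-c\min\{1,\Lambda_kr^2/N\}\bigr),\qquad k\ge1.
\end{equation}

We have $D^m(x,x)-p=p\sum_{k\ge1}h_k\mu_k^m$, and $p\sum_kh_k\mu_k^4\le q$ by
Lemma~\ref{lem:clustering}. If $r\ge r_0$, with $r_0\le1$, then
\eqref{eq:eigenvalues} gives $D^m(x,x)-p\le qe^{-cr_0^2(m-4)}$ for $m\ge4$.
Since $D^3(x,x)=q\ge p$, this proves $\beta\le C_{r_0}q$.

It remains to treat $r<r_0$, for a small absolute constant $r_0$. For
$m\ge4$,
\[
 D^m(x,x)-p\le e^{-c(m-4)}+r^NT(cmr^2),\qquad
 T(t)=\sum_{k\ge1}h_ke^{-t\Lambda_k/N}.
\]
Since $t\Lambda_k/N\ge tk^2/N\ge2k\sqrt t-N$, the generating function gives
$T(t)\le(C/\sqrt t)^N$ for $t\le1$. For $t\ge1$ it follows that
$T(t)\le C^Ne^{-t}$. Thus $r^NT(cmr^2)$ is at most $(C/m)^{N/2}$ or at most
$(Cr)^Ne^{-cmr^2}$. If $m\ge C$ and $Cr_0\le1$, both are at most $Cm^{-14}$,
uniformly in $N\ge32$. For bounded $m$ use $D^m(x,x)\le1$. Together with
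Lemma~\ref{lem:clustering}, this gives
\[
 D^m(x,x)-p\le\min\{q,Cm^{-14}\}\le C\sqrt q\,m^{-7},\qquad m\ge3.\qedhere
\]
\end{proof}

\subsection{The flat torus}

\begin{proof}[Proof of Lemma~\ref{lem:torus}]
Rescale so that the connection ball $K$ has volume one and the torus has
side $\ell=V^{1/d}$. Let $f=\one_K$. Its Fourier transform satisfies
$|\hat f(z)|\le\exp(-c_K\min\{1,|z|^2\})$. Use Parseval's identity for
$|z|\ge1$, and compare with a Gaussian integral for $|z|<1$. This gives,
uniformly in large $\ell$,
\[
 D^m(x,x)-p=V^{-1}\sum_{z\in\ell^{-1}\mathbb Z^d\setminus\{0\}}\hat f(z)^m
 \le C_Km^{-d/2}.
\]
As $d/2>7$, it suffices to consider each fixed $m\ge3$. For large $\ell$ we
have $D^m(x,x)=f^{*m}(0)$. Beckner's sharp form of Young's
inequality~\cite{Beckner}, with all $m$ exponents equal to $m/(m-1)$, gives
\[
 f^{*m}(0)\le\Bigl(\frac1m\Bigl(\frac m{m-1}\Bigr)^{m-1}\Bigr)^{d/2}
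 \|f\|_{m/(m-1)}^m\le(e/m)^{d/2}.\qedhere
\]
\end{proof}

\section*{AI assistance}

This paper was produced by an AI system, with~\cite{Hu} as its starting
point. The author of~\cite{Hu} took no part in it.

\end{document}
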